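# Pólya's inequality within ten percent, and the sharp Weyl remainder, for arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension, each Dirichlet eigenvalue of every open set of finite measure is at least $\pi/(2\sqrt3)>0.906$ times the lower bound conjectured by Pólya. An analogous bound holds for Neumann eigenvalues. The same method bounds the remainder in Weyl's law by the volume of a boundary layer one wavelength thick, which removes Courant's logarithm for Lipschitz and convex domains. It follows that Berezin's inequality holds with its sharp constant for some Riesz exponent $\gamma<1$ on all open sets. Finally, we answer a question of Frank, Loss and Weidl: their magnetic Pólya inequality holds for all simply connected domains and fails for certain annuli.

## 1. Results

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be open with finite measure. Let $\lambda_1\le\lambda_2\le\dots$ be its Dirichlet eigenvalues and $N(\lambda)=\#\{n:\lambda_n<\lambda\}$. With $\omega_d$ the volume of the unit ball, put
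$$\mathcal W(\lambda)=(2\pi)^{-d}\omega_d|\Omega|\lambda^{d/2},\qquad w_n=4\pi^2\Big(\frac{n}{\omega_d|\Omega|}\Big)^{2/d}.$$
Let $0=\mu_0\le\mu_1\le\dots$ be the Neumann min–max values and $N^{\rm Neu}(\lambda)=\#\{n\ge0:\mu_n<\lambda\}$.

Pólya conjectured that $N\le\mathcal W\le N^{\rm Neu}$, that is, $\mu_n\le w_n\le\lambda_n$. The Dirichlet inequality is known for tiling domains [P] and for balls [FLPS]. Tang and Wang [TW] recently proved it for bounded simply connected planar domains; see [NP] for the Neumann counterpart. The conjecture is open for general multiply connected planar domains and for general domains in dimension $d\ge3$. We do not prove it in full.

### Universal bounds

For arbitrary $\Omega$, the inequalities of Berezin [B] and Li–Yau [LY] give $\lambda_n\ge\frac d{d+2}w_n$. Wang and Xie [WX1, WX2] recently improved this coefficient, starting with $0.538$ in place of $1/2$ for $d=2$. Speciel [Sp] obtained $2/3$ in the plane. For Neumann eigenvalues the general bound is Kröger's, $N^{\rm Neu}\ge\frac2{d+2}\mathcal W$ [K].

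Define
$$\kappa_d=\frac{2\,\Gamma(\frac d2+1)}{\sqrt\pi\,\Gamma(\frac{d+3}2)},\qquad \alpha_d=\kappa_d\,\frac{\sqrt d}2\Big(1+\frac1d\Big)^{(d+1)/2}.$$

**Theorem 1.** *For all $\lambda>0$, $N(\lambda)\le\alpha_d\mathcal W(\lambda)$. If $\Omega$ is bounded, then also $N^{\rm Neu}(\lambda)\ge\kappa_d\mathcal W(\lambda)$. In particular, under these respective assumptions, in every dimension and for all $n\ge1$,*
$$\lambda_n\ge\frac{\pi}{2\sqrt3}\,w_n,\qquad \mu_n\le1.22\,w_n .$$

The constants for the counting functions compare as follows.

| $d$ | 2 | 3 | 4 | 5 | $d\to\infty$ |
|---|---|---|---|---|---|
| $\alpha_d$ | 1.1027 | 1.1547 | 1.1863 | 1.2075 | $\sqrt{2e/\pi}$ |
| Berezin–Li–Yau | 2 | 2.152 | 2.25 | 2.319 | $e$ |
| $\kappa_d$ | 0.8488 | 0.75 | 0.6791 | 0.625 | $\sim\sqrt{8/(\pi d)}$ |
| Kröger | 0.5 | 0.4 | 0.333 | 0.286 | $\sim2/d$ |

### The remainder in Weyl's law

Courant's method [C] gives $N-\mathcal W=O(\lambda^{(d-1)/2}\log\lambda)$ for Lipschitz domains; see [NS, JL]. To my knowledge, the logarithm had been removed only under further smoothness assumptions, beginning with Seeley [Se], or for Riesz means of positive order (Frank–Larson [FL1]). Put
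$$M(r)=|\{x\in\Omega:\operatorname{dist}(x,\Omega^c)<r\}|,\qquad \delta(r)=\sup_{|h|<r}|\Omega\,\triangle\,(\Omega+h)|\le 2M(r).$$

**Theorem 2.** *There is a constant $C$, depending only on $d$, such that for every open $\Omega$ of finite measure and every $\lambda>0$,*
$$-C\lambda^{d/2}M(\lambda^{-1/2})\le N(\lambda)-\mathcal W(\lambda)\le C\lambda^{d/2}\delta(\lambda^{-1/2}).$$

Thus $N=\mathcal W+O(\lambda^{(d-1)/2})$ for every bounded Lipschitz domain, and this order is optimal already for a cube. For convex $\Omega$ one has $M(r)\le r|\partial\Omega|$, so $|N-\mathcal W|\le 2C|\partial\Omega|\lambda^{(d-1)/2}$. For every open set of finite measure and finite perimeter, $N\le\mathcal W+C\operatorname{Per}(\Omega)\lambda^{(d-1)/2}$.

### Berezin's inequality below exponent one

Berezin's inequality states that, for $\gamma\ge1$,
$$\sum_n(\lambda-\lambda_n)_+^\gamma\le\frac{|\Omega|}{(2\pi)^d}\int_{\mathbb R^d}(\lambda-|\xi|^2)_+^\gamma\,d\xi.\tag{1}$$
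Pólya's conjecture is the case $\gamma=0$. Frank and Larson [FL2] reached some $\gamma<1$ for convex domains.

**Theorem 3.** *There is $\gamma_d<1$ such that (1) holds for all $\gamma\ge\gamma_d$, all $\lambda>0$ and all open sets $\Omega\subset\mathbb R^d$ of finite measure.*

### Constant magnetic fields

For $d=2$ and $B>0$, let $N_B(\lambda)$ count the Dirichlet eigenvalues below $\lambda$ of $(-i\nabla-\frac B2(-x_2,x_1))^2$. Frank, Loss and Weidl [FLW] showed that the factor $2$ in $N_B\le2\mathcal W$ is optimal, and that the magnetic version of (1) fails for every $\gamma<1$. So the proofs of Theorems 1 and 3 must use the absence of a field.

For tiling domains they proved
$$N_B(\lambda)\le\frac{B|\Omega|}{2\pi}\,\#\{k\ge0:(2k+1)B<\lambda\},\tag{2}$$
and they asked whether this holds in general. Baur [Ba1] recently proved it for the disk.

**Theorem 4.** *Inequality (2) holds for all $B,\lambda>0$ on every simply connected planar domain of finite area. For every $B>0$ it fails at $\lambda=3B$ on some annulus.*

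### Method

As in the lifting arguments of Laptev and Weidl [La, LW], we regard $-\Delta$ as an operator-valued ordinary differential operator in one coordinate $t$. We count its eigenvalues by a matrix Prüfer angle (see [A] for the classical theory). The new point is to measure this angle relative to one Fourier multiplier $Y$ in the other variables, *independent of $t$*. Then a change of the cross-section, however rough, cannot increase the angle. The growth rate of the angle is a trace, which can be computed as in [B, LY, K].

Below, $n_-$ is the maximal dimension of a subspace on which a Hermitian form is negative definite, and $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm. Constants denoted $C$ depend only on $d$.

## 2. A phase for dissipative forms

Let $Z=H+iK$ be a form on a finite-dimensional complex space, with $H,K$ Hermitian and $K\ge0$. We identify forms with matrices and define
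$$\Theta(Z)=\int_{\mathbb R}n_-(H+sK)\,\frac{ds}{1+s^2}.$$
This does not depend on the choice of basis.

**Lemma 5.**

(a) *Restricting $Z$ to a subspace does not increase $\Theta$. Also $\Theta(Z)\le\pi n_-(H)+\frac\pi2\operatorname{rank}K$, with equality if $K=0$.*

(b) *If $\operatorname{Im}Z_1\ge0$ and $\operatorname{Im}Z_2>0$, then*
$$\Theta\begin{pmatrix}Z_1&F^*\\F&Z_2\end{pmatrix}=\Theta(Z_2)+\Theta(Z_1-F^*Z_2^{-1}F).$$

(c) *If $G$ is a linear map into a Hilbert space with $G^*G\le K$, and $T$ is Hilbert–Schmidt on that space, then $\Theta(Z-G^*T^*TG)\le\Theta(Z)+\|T\|_{\rm HS}^2$.*

*Proof.* Restriction does not increase $n_-$. Moreover, $n_-(H+sK)$ is at most $n_-(H)$ for $s\ge0$, and at most $n_-(H)+\operatorname{rank}K$ for $s<0$. This proves (a).

For any orthogonal projection $P$,
$$\Theta\big(Z+(\varepsilon+i\varepsilon^2)P\big)\to\Theta(Z)\qquad(\varepsilon\downarrow0).$$
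Indeed, for fixed $s$ the perturbation $(\varepsilon+s\varepsilon^2)P$ is eventually small and nonnegative, so it leaves $n_-$ unchanged, and dominated convergence applies. We may therefore assume $\operatorname{Im}Z_1>0$ in (b) and $K>0$ in (c).

When $K>0$, let $h_j$ be the eigenvalues of $K^{-1/2}HK^{-1/2}$. Then
$$\Theta(Z)=\sum_j\operatorname{arccot}h_j,\qquad \det Z=\det K\prod_j(h_j+i),$$
where $\operatorname{arccot}$ takes values in $(0,\pi)$. So $\Theta$ is a continuous argument of $\det Z$ on $\{K>0\}$.

All three matrices in (b) now have positive definite imaginary part. By Schur's determinant formula, the two sides agree modulo $2\pi$. Replace $F$ by $\tau F$ with $0\le\tau\le1$. The two sides are continuous in $\tau$ and equal at $\tau=0$, so they are equal at $\tau=1$.

In (c), the perturbation lowers the ordered eigenvalues $h_j$ by a total of $\|TGK^{-1/2}\|_{\rm HS}^2\le\|T\|_{\rm HS}^2$. Since $\operatorname{arccot}$ is 1-Lipschitz, (c) follows. ∎

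**Lemma 6.** *Let $A,Y>0$ act on a finite-dimensional Hilbert space $E$, and suppose the eigenvalues of $\ell A^{-1}Y$ lie in $(0,\pi)$. Put*
$$\beta(v,w)=\min_{u(0)=v,\ u(\ell)=w}\int_0^\ell\big(\langle u',Au'\rangle-\langle Yu,A^{-1}Yu\rangle\big)dt .$$
*Let $q(x)$ be a Hermitian form on a finite-dimensional space, and let $v=v(x)\in E$ depend linearly on $x$. Then*
$$\Theta\big(q(x)+\beta(v,w)+i\langle w,Yw\rangle\big)=\Theta\big(q(x)+i\langle v,Yv\rangle\big)+\ell\operatorname{tr}A^{-1}Y,$$
*where the left side is a form in $(x,w)$ and the right side is a form in $x$.*

*Proof.* Choose a basis in which the form of $A$ is the identity and the form of $Y$ is diagonal, with entries $y_j$. The $y_j$ are the eigenvalues of $A^{-1}Y$. The integrand becomes $\sum_j(|u_j'|^2-y_j^2|u_j|^2)$, so
$$\beta(v,w)=\sum_j\Big(y_j\cot(\ell y_j)\,(|v_j|^2+|w_j|^2)-\frac{2y_j}{\sin\ell y_j}\operatorname{Re}\bar v_jw_j\Big).$$
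The $w$-block of the form on the left is $\operatorname{diag}\big(y_j(\cot\ell y_j+i)\big)$, whose phase is $\ell\sum_jy_j$. Now apply Lemma 5(b) and the identity
$$y\cot\ell y-\frac{y^2/\sin^2\ell y}{y(\cot\ell y+i)}=iy.\qquad∎$$

## 3. Two one-dimensional estimates

**Proposition 7.** *Let $Y\ge0$ and $\frac12\le A\le1$ be bounded operators on a separable Hilbert space $\mathcal H$. Let $Q_t$ be mutually commuting orthogonal projections and let $T_t$ be Hilbert–Schmidt operators. Assume that both are step functions of $t$, vanishing outside a bounded interval. Let $V\subset H^1(\mathbb R;\mathcal H)$ be finite-dimensional. Suppose each $u\in V\setminus\{0\}$ satisfies $u(t)=Q_tu(t)$ a.e. and*
$$\int\langle u',Au'\rangle\,dt<\int\big(\|Q_tYu\|^2+\|T_tY^{1/2}u\|^2\big)dt.\tag{3}$$
*Then*
$$\pi\dim V\le\int\big(\|A^{-1/2}Q_tY^{1/2}\|_{\rm HS}^2+\|T_t\|_{\rm HS}^2\big)dt.$$

*Proof.* **Reduction to finite dimensions.** The $Q_t$ form a finite commuting family. Hence there are finite-rank orthogonal projections $P$ that commute with all $Q_t$ and tend strongly to $1$. Put $\tilde Y=PYP+\varepsilon P$.

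Since $V$ is finite-dimensional, we can fix $P$ such that, for all small $\varepsilon>0$, inequality (3) persists when $u$ is replaced by $Pu$ and $Q_tY$ by $Q_t\tilde Y$. Strictness makes $u\mapsto Pu$ injective on $V$. We may thus assume $u=Pu$.

**Discretization.** Take a partition $t_0<\dots<t_r$ containing all jumps of $Q_t$ and $T_t$, with steps $\ell_k=t_k-t_{k-1}$. For $t\in(t_{k-1},t_k)$ write $E_k=\operatorname{Ran}PQ_t$ and $T_k=T_t$. Let $A_k,Y_k>0$ be the compressions of $A,\tilde Y$ to $E_k$. For a fine partition, Lemma 6 applies to $(A_k,Y_k,\ell_k)$ and defines a form $\beta_k$.

By continuity of $u$, the value $v_k=u(t_k)$ lies in $F_k:=E_k\cap E_{k+1}$, where $F_0=F_r=\{0\}$. On $F_0\oplus\dots\oplus F_k$ define
$$q_k=\sum_{j=1}^k\big(\beta_j(v_{j-1},v_j)-\ell_j\|T_jY^{1/2}v_j\|^2\big).$$
On the $k$-th interval, $\|Q_t\tilde Yu\|^2=\|Y_ku\|^2\le\langle Y_ku,A_k^{-1}Y_ku\rangle$, because $A_k\le1$. The $T$-terms in $q_r$ form a Riemann sum for the last term of (3). So, for a sufficiently fine partition, $q_r<0$ on the nodal values of every $u\in V\setminus\{0\}$. Therefore $\dim V\le n_-(q_r)$.

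**Counting.** Let $\Theta_k=\Theta(q_k+i\langle v_k,\tilde Yv_k\rangle)$. Then $\Theta_0=0$ and $\Theta_r=\pi n_-(q_r)$. In $\Theta_k$, enlarge the range of $v_k$ from $F_k$ to $E_k$ by Lemma 5(a). Next remove the $T_k$-term by Lemma 5(c), and then apply Lemma 6. The forms of $Y_k$ and $\tilde Y$ agree on $F_{k-1}$, so we obtain
$$\Theta_k\le\Theta_{k-1}+\ell_k\big(\operatorname{tr}A_k^{-1}Y_k+\|T_k\|_{\rm HS}^2\big).$$

Finally, extend $A_k^{-1}$ by zero to $\mathcal H$. For $f\in\mathcal H$,
$$\langle f,A_k^{-1}f\rangle=\sup_{g\in E_k}\big(2\operatorname{Re}\langle Q_tf,g\rangle-\langle g,Ag\rangle\big)\le\langle Q_tf,A^{-1}Q_tf\rangle .$$
Hence $\operatorname{tr}A_k^{-1}Y_k\le\|A^{-1/2}Q_tY^{1/2}\|_{\rm HS}^2+2\varepsilon\operatorname{rank}P$. Sum over $k$ and let $\varepsilon\to0$. ∎

**Proposition 8.** *Let $Y>0$ and $U_t\ge0$ act on a finite-dimensional Hilbert space $E$, with $U_t$ bounded and measurable on a compact interval $I$. On $H^1(I;E)$ put*
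$$q(v)=\int_I\big(\|v'\|^2-\|Yv\|^2+\langle v,U_tv\rangle\big)dt .$$
*Then $\pi n_-(q)\ge\int_I\operatorname{tr}(Y-Y^{-1}U_t)\,dt$.*

*Proof.* Fix $\varepsilon>0$ and divide $I$ into $r$ intervals of small length $\ell$, with endpoints $t_k$. Let $\beta$ be as in Lemma 6 with $A=1$. On $E^{k+1}$ define
$$q_k=\sum_{j=1}^k\big(\beta(v_{j-1},v_j)+\langle v_j,\bar U_jv_j\rangle\big),\qquad \bar U_j=\int_{t_{j-1}}^{t_j}(U_t+\varepsilon)\,dt,$$
and put $\Theta_k=\Theta(q_k+i\langle v_k,Yv_k\rangle)$.

We have $\Theta_0=\frac\pi2\dim E$, and $\Theta_r\le\pi n_-(q_r)+\frac\pi2\dim E$ by Lemma 5(a). Lemma 5(c) with $T=\bar U_k^{1/2}Y^{-1/2}$, together with Lemma 6, gives
$$\Theta_k\ge\Theta_{k-1}+\ell\operatorname{tr}Y-\operatorname{tr}Y^{-1}\bar U_k .$$
Thus $\pi n_-(q_r)\ge\int_I\operatorname{tr}\big(Y-Y^{-1}(U_t+\varepsilon)\big)dt$.

Given nodal values with $q_r<0$, interpolate them by the minimizers defining $\beta$. The resulting function $v$ depends linearly on the nodal values and satisfies $\|v'\|_{L^2}\le\|Y\|\|v\|_{L^2}$. Consequently
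$$\Big|\sum_j\langle v_j,\bar U_jv_j\rangle-\int_I\langle v,(U_t+\varepsilon)v\rangle dt\Big|\le2\ell\sup_t\|U_t+\varepsilon\|\,\|v\|_{L^2}\|v'\|_{L^2}\le\varepsilon\|v\|_{L^2}^2$$
when $\ell$ is small. Hence $q(v)<0$, and $n_-(q)\ge n_-(q_r)$. Let $\varepsilon\to0$. ∎

## 4. Proof of Theorem 1

By scaling, we take $\lambda=1$ in Sections 4–6. Write $x=(t,y)\in\mathbb R\times\mathbb R^m$ with $m=d-1$. Let $\eta$ be dual to $y$. Functions of $\eta$ also denote the corresponding Fourier multipliers, and the Fourier transform is unitary. Put
$$I_\gamma=\int_{\mathbb R^m}(1-|\eta|^2)_+^\gamma\frac{d\eta}{(2\pi)^m}=\frac{\Gamma(\gamma+1)}{(4\pi)^{m/2}\Gamma(\gamma+1+\frac m2)}.$$
Then $\pi\mathcal W(1)=I_{1/2}|\Omega|$ and $I_1=\kappa_dI_{1/2}$.

**Dirichlet bound.** By density, there is a space $V\subset C_c^\infty(\Omega)$ of dimension $N(1)$ such that
$$\|\nabla u\|^2<\|u\|^2\qquad(u\in V\setminus\{0\}).\tag{4}$$
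Choose a finite union $\Sigma\subset\Omega$ of closed dyadic cubes containing the supports of all $u\in V$. We can make $|\Omega\setminus\Sigma|$ arbitrarily small. Let $Q_t$ be multiplication by $1_\Sigma(t,\cdot)$ on $\mathcal H=L^2(\mathbb R^m)$.

For $c>0$ take $Y=(1+c^2-|\eta|^2)_+/(2c)$. On each slice $u=Q_tu$, so
$$\|Q_tYu\|^2\ge2c\langle u,Yu\rangle-c^2\|u\|^2\ge\|u\|^2-\|\nabla_yu\|^2 .$$
Thus (4) implies (3) with $A=1$ and $T_t=0$. Proposition 7 gives
$$\pi N(1)\le|\Sigma|\int Y(\eta)\frac{d\eta}{(2\pi)^m}\le|\Omega|\,I_1\frac{(1+c^2)^{(d+1)/2}}{2c}.$$
The choice $c^2=1/d$ yields $N(1)\le\alpha_d\mathcal W(1)$.

**Neumann bound.** Suppose $\Omega\subset(0,L)^d$, and let $\Omega_t$ denote its slices. Let $\mathbb T=(\mathbb R/L\mathbb Z)^m$. Let $E\subset L^2(\mathbb T)$ be spanned by
$$e_\eta=L^{-m/2}e^{i\eta\cdot y},\qquad\eta\in\tfrac{2\pi}L\mathbb Z^m,\quad|\eta|<1 .$$
Apply Proposition 8 on $I=[0,L]$ with $Y=1$ and
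$$\langle v,U_tv\rangle=\int_{\mathbb T\setminus\Omega_t}|v|^2dy+\int_{\Omega_t}|\nabla_yv|^2dy .$$
Then $\int_\Omega(|\nabla v|^2-|v|^2)\le q(v)$. In particular, restriction to $\Omega$ is injective on any subspace where $q$ is negative definite. Hence
$$\pi N^{\rm Neu}(1)\ge\int_I\operatorname{tr}(1-U_t)\,dt=|\Omega|\,L^{-m}\sum_\eta(1-|\eta|^2).$$
As $L\to\infty$, the right side tends to $I_1|\Omega|=\pi\kappa_d\mathcal W(1)$.

**Numerical constants.** These two bounds give $\lambda_n\ge\alpha_d^{-2/d}w_n$ and $\mu_n\le\kappa_d^{-2/d}w_n$. We have $\alpha_2=2\sqrt3/\pi$, and the remaining claims for $d\le5$ follow from the table. Log-convexity of $\Gamma$ gives
$$\frac8{\pi(d+2)}\le\kappa_d^2\le\frac8{\pi(d+1)},\qquad\text{hence}\qquad\alpha_d^2<\frac{2e}\pi .$$
For $d\ge6$ this yields $\alpha_d^{-2/d}>0.91$ and $\kappa_d^{-2}\le\pi(d+2)/8\le1.22^d$. ∎

## 5. Proof of Theorem 2

Now take
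$$Y=(1-|\eta|^2)_+^{1/2},\qquad X=(|\eta|^2-1)_+^{1/2},\qquad\Pi=1_{\{|\eta|<1\}},\qquad\Pi^\perp=1-\Pi .$$
This $Y$ produces exactly the Weyl term. The errors will be controlled by
$$\mathcal E(f)=\int_{\mathbb R^d}\min(1,|\xi|^{3/2})\,|\hat f(\xi)|^2d\xi .$$
No logarithm appears, because the exponent $3/2$ is greater than $1$.

**Lemma 9.** *If $f\in L^1(\mathbb R^d)$ and $0\le f\le1$, then $\mathcal E(f)\le C\sup_{|h|<1}\|f(\cdot+h)-f\|_{L^1}$.*

*Proof.* Denote the supremum by $\delta_f$. By considering the least $j\ge0$ with $2^j|\xi|\ge1$, we see that
$$\min(1,|\xi|^{3/2})\le C\sum_{j\ge0}2^{-3j/2}\int_{|h|<1}|e^{i2^jh\cdot\xi}-1|^2dh .$$
For $|h|<1$, we have $\|f(\cdot+2^jh)-f\|_{L^2}^2\le\|f(\cdot+2^jh)-f\|_{L^1}\le2^j\delta_f$. Plancherel's theorem gives $\mathcal E(f)\le C\delta_f\sum_j2^{-j/2}$. ∎

**Lemma 10.** *For $p\in\mathbb R^m$, each of the following integrals is at most $C\min(1,|p|^{3/2})$:*
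$$J_1(p)=\int_{|\eta|>1}Y(\eta+p)\,d\eta,\qquad J_2(p)=\int_{|\eta|>1}\frac{Y(\eta+p)^2}{X(\eta)}\,d\eta,$$
$$J_3(p)=\int_{|\eta|<1}\frac{(Y(\eta+p)-Y(\eta))^2}{Y(\eta)}\,d\eta,\qquad J_4(p)=\int_{|\eta|<1}\frac{g(\eta,p)_+}{Y(\eta)}\,d\eta,$$
*where $g(\eta,p)=\frac12Y(\eta+p)^2+\frac12Y(\eta-p)^2-Y(\eta)^2$.*

*Proof.* Put $s=\big||\eta|-1\big|$. The denominators are at least $s^{1/2}$, and $0\le Y\le1$ has bounded support. So the integrals are bounded uniformly in $p$.

Let $|p|\le1$. The integrands of $J_1,J_2,J_4$ vanish unless $s\le|p|$. For $J_4$ this follows from the concavity of $Y^2$ on the unit ball. Since $Y^2$ is 2-Lipschitz, these three integrands are at most $2|p|s^{-1/2}$. The integrand of $J_3$ is at most $\min(2|p|,4|p|^2/s)\,s^{-1/2}$. Integration in $s$ finishes the proof. ∎

### The upper bound

Take $V,\Sigma,Q_t$ as in Section 4. Inequality (4) says that, with norms in $L^2(\mathbb R^d)$,
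$$\|\partial_tu\|^2+\|Xu\|^2<\|Yu\|^2=\|Q_tYu\|^2+\|(1-Q_t)Yu\|^2.\tag{5}$$
Since $u=Q_tu$ and $Y\Pi^\perp=0$,
$$(1-Q_t)Yu=[Y,Q_t]u=[Y,Q_t]\Pi u+YQ_t\Pi^\perp u .$$
Let $\tau$ be dual to $t$. Define
$$T_t=\sqrt2\,[Y,Q_t]\,\Pi Y^{-1/2},\qquad\Lambda=(\tfrac12\tau^2+X^2)^{1/2},\qquad S=\sqrt2\,Y1_\Sigma\Pi^\perp\Lambda^{-1},$$
where $T_t$ acts on $L^2(\mathbb R^m)$ and $S$ on $L^2(\mathbb R^d)$. Then
$$\|(1-Q_t)Yu\|^2\le\|T_tY^{1/2}u\|^2+\|S\Lambda\Pi^\perp u\|^2.\tag{6}$$

We compute Hilbert–Schmidt norms from the kernels in Fourier space. Using Plancherel's theorem in $t$ and $\int(\frac12\tau^2+X^2)^{-1}d\tau=\sqrt2\pi/X$, we find that the three quantities
$$\int\|\Pi^\perp Q_tY^{1/2}\|_{\rm HS}^2dt,\qquad\|S\|_{\rm HS}^2,\qquad\int\|T_t\|_{\rm HS}^2dt\tag{7}$$
are constant multiples of $\iint|\hat1_\Sigma(\sigma,p)|^2J_i(p)\,d\sigma\,dp$, for $i=1,2,3$ respectively. By Lemma 10, each is at most $C\mathcal E(1_\Sigma)$. In particular, $S$ and $T_t$ extend to Hilbert–Schmidt operators.

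The operator $S$ has at most $\|S\|_{\rm HS}^2$ singular values greater than $1$. Hence there is a subspace $V'\subset V$ of codimension at most $\|S\|_{\rm HS}^2$ on which
$$\|S\Lambda\Pi^\perp u\|^2\le\|\Lambda\Pi^\perp u\|^2=\tfrac12\|\Pi^\perp\partial_tu\|^2+\|Xu\|^2 .$$
Together with (5) and (6), this shows that $V'$ satisfies (3) with $A=1-\frac12\Pi^\perp$. Since $A^{-1}=1+\Pi^\perp$, Proposition 7 gives
$$\pi\dim V'\le\int\big(\|Q_tY^{1/2}\|_{\rm HS}^2+\|\Pi^\perp Q_tY^{1/2}\|_{\rm HS}^2+\|T_t\|_{\rm HS}^2\big)dt .$$
The first term integrates to $I_{1/2}|\Sigma|\le\pi\mathcal W(1)$. The bounds on (7) now give $N(1)\le\mathcal W(1)+C\mathcal E(1_\Sigma)$. Let $|\Omega\setminus\Sigma|\to0$ and apply Lemma 9 to obtain
$$N(1)\le\mathcal W(1)+C\delta(1).$$

### The lower bound

Put
$$\theta(x)=\tfrac\pi2\min\big(1,(2\operatorname{dist}(x,\Omega^c)-1)_+\big),\qquad\varphi=\sin\theta,\quad\psi=\cos\theta,\quad f=1-\psi .$$
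Since $|\Omega|<\infty$, the Lipschitz function $\theta$ has compact support in $\Omega$. We have
$$\int\varphi^2\ge|\Omega|-M(1),\qquad\int|\nabla\theta|^2\le\pi^2M(1),\qquad\mathcal E(f)\le CM(1).\tag{8}$$
The last bound follows from Lemma 9, since $\|f-1_\Omega\|_{L^1}\le M(1)$ and $\delta(1)\le2M(1)$.

After a translation, $\operatorname{supp}\theta$ lies in the interior of $I\times[0,L]^m$, for a fixed compact interval $I$ and all large $L$. Fix $\rho<1$. Let $E\subset L^2(\mathbb T)$ be spanned by the functions $e_\eta$ of Section 4 with $|\eta|\le\rho$.

For $v\in H^1(I;E)$, the IMS localization identity reads
$$|\nabla(\varphi v)|^2+|\nabla(\psi v)|^2=|\nabla v|^2+|\nabla\theta|^2|v|^2 .$$
On $I\times\mathbb T$ we also have $\|\psi v\|^2-\|\nabla(\psi v)\|^2\le\|Y\psi v\|^2$. Therefore
$$\int_\Omega\big(|\nabla(\varphi v)|^2-|\varphi v|^2\big)\le\int_I\big(\|v'\|^2-\|Yv\|^2+\langle v,U_tv\rangle\big)dt,$$
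where $U_t\ge0$ is the compression of $\psi Y^2\psi+|\nabla\theta|^2$ to $E$. Since $\varphi v\in H_0^1(\Omega)$, Proposition 8 yields
$$\pi N(1)\ge\int_I\sum_{|\eta|\le\rho}\frac{Y(\eta)^2-\langle e_\eta,U_te_\eta\rangle}{Y(\eta)}\,dt.\tag{9}$$

Write $\psi(t,y)=\sum_pc_pe^{ip\cdot y}$, with $p\in\frac{2\pi}L\mathbb Z^m$, and put $f_t=f(t,\cdot)$. Then
$$\|Y\psi e_\eta\|^2=\sum_p|c_p|^2Y(\eta+p)^2,\qquad\sum_p|c_p|^2=1-L^{-m}\int\varphi^2dy .$$
For $p\ne0$, we have $|c_p|^2=|c_{-p}|^2=(2\pi)^mL^{-2m}|\hat f_t(p)|^2$. So the numerator in (9) equals
$$L^{-m}\Big(Y(\eta)^2\int\varphi^2dy-\int|\nabla\theta|^2dy-\Big(\frac{2\pi}L\Big)^m\sum_p|\hat f_t(p)|^2g(\eta,p)\Big).$$

Replace $g$ by $g_+$, which vanishes for $|p|\ge2$. The sums are then Riemann sums of bounded continuous functions over bounded regions. Letting $L\to\infty$ and then $\rho\to1$, we obtain
$$\pi N(1)\ge I_{1/2}\int\varphi^2-C\int|\nabla\theta|^2-C\iint|\hat f_t(p)|^2J_4(p)\,dp\,dt .$$
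By Lemma 10, the last integral is at most $C\mathcal E(f)$. Now (8) gives $N(1)\ge\mathcal W(1)-CM(1)$. ∎

## 6. Proof of Theorem 3

Put $D(\nu)=\mathcal W(\nu)-N(\nu)$. We first show that the deficit in Berezin's inequality controls the error term in the upper bound of Theorem 2.

**Lemma 11.** *There is $c_0=c_0(d)>0$ such that $\int_0^1D(\nu)\,d\nu\ge c_0\,\delta(1)$.*

*Proof.* Let $(u_j)$ be an orthonormal basis of Dirichlet eigenfunctions, extended by zero. Define
$$P_<(\xi,\xi')=\sum_{\lambda_j<1}\hat u_j(\xi)\overline{\hat u_j(\xi')},$$
and define $P_\ge$ likewise with $\lambda_j\ge1$. Parseval's identity gives $P_<+P_\ge=(2\pi)^{-d/2}\hat1_\Omega(\xi-\xi')$.

Put $a(\xi)=(1-|\xi|^2)_+$ and $b(\xi)=(|\xi|^2-1)_+$. Then
$$\int_0^1\mathcal W\,d\nu=\int a\sum_j|\hat u_j|^2d\xi,\qquad\int_0^1N\,d\nu=\int(a-b)\sum_{\lambda_j<1}|\hat u_j|^2d\xi .$$
Subtracting, and using the orthonormality of the $\hat u_j$, we get
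$$\begin{aligned}\int_0^1D\,d\nu&=\iint\big(a(\xi)|P_\ge(\xi,\xi')|^2+b(\xi')|P_<(\xi,\xi')|^2\big)\,d\xi\,d\xi'\\&\ge\frac1{2(2\pi)^d}\int|\hat1_\Omega(p)|^2\int\min\big(a(\xi),b(\xi+p)\big)\,d\xi\,dp .\end{aligned}$$

Let $s=\min(1,|p|)$. Consider those $\xi$ with $1-s/4<|\xi|<1-s/8$ that make an angle of at most $\pi/3$ with $p$. For them, $a(\xi)\ge s/8$ and $|\xi+p|\ge1+s/4$. They form a set of measure at least $s/C$. So the inner integral is at least $s^2/C$.

On the other hand, for $|h|<1$,
$$|\Omega\,\triangle\,(\Omega+h)|=\int|e^{ih\cdot p}-1|^2|\hat1_\Omega(p)|^2dp\le4\int\min(1,|p|^2)|\hat1_\Omega(p)|^2dp .$$
Combining the two estimates proves the lemma. ∎

The triangle inequality gives $\delta(r)\le2r\delta(1)$ for $r\ge1$. By Theorem 2, there is therefore $C_0=C_0(d)$ such that
$$D(\nu)\ge-C_0\,\delta(1)\qquad(0<\nu\le1).$$
For $\lambda=1$ and $0<\gamma\le1$, the right side of (1) minus its left side equals
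$$\begin{aligned}\gamma\int_0^1(1-\nu)^{\gamma-1}D\,d\nu&=\gamma\int_0^1D\,d\nu+\gamma\int_0^1\big((1-\nu)^{\gamma-1}-1\big)D\,d\nu\\&\ge\big(\gamma c_0-(1-\gamma)C_0\big)\,\delta(1).\end{aligned}$$
This is nonnegative for $\gamma\ge\gamma_d:=C_0/(C_0+c_0)$. The range $\gamma>1$ is Berezin's theorem. ∎

## 7. Proof of Theorem 4

This section is independent of Sections 2–6. The use of a boundary monodromy is suggested by the recent work on the non-magnetic problem [TW, Ba2, NP]. At a Landau level, a finite-dimensional monodromy suffices.

By scaling take $B=2$, and write $z=x_1+ix_2$. The operator is $4a^*a+2$, where
$$a=\partial_{\bar z}+z/2,\qquad a^*=-\partial_z+\bar z/2,\qquad[a,a^*]=1 .$$
There is no spectrum below $B$. So (2) is equivalent to the following statement, for all integers $n\ge1$ and all subspaces $V\subset C_c^\infty(\Omega)$ of finite dimension:
$$\|au\|^2<n\|u\|^2\ \text{ on }V\setminus\{0\}\quad\Longrightarrow\quad\dim V\le n|\Omega|/\pi.\tag{10}$$

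### Simply connected domains

Exhaust $\Omega$ by images of disks under a Riemann map. We may then assume that $\Omega$ is the image of the unit disk under a map $\chi$ that is conformal near the closed disk. Parametrize $\partial\Omega$ by $\chi(e^{i\theta})$.

**A connection with curvature of rank one.** On $\mathbb C^n$ define $(Ts)_j=\sqrt{n-j}\,s_{j+1}$ for $j<n$, and $(Ts)_n=0$. Then $[T,T^*]=\operatorname{diag}(n-1,-1,\dots,-1)$. Hence $b=a-T$ and $b^*=a^*-T^*$ satisfy
$$[b,b^*]=\operatorname{diag}(n,0,\dots,0).$$
The connection $\nabla s=(bs)\,d\bar z-(b^*s)\,dz$ is unitary. For $s\in C^2(\overline\Omega;\mathbb C^n)$, Stokes' theorem gives
$$\mathcal Q(s):=\int_\Omega\big(|bs|^2+n|s_1|^2-|b^*s|^2\big)dx=\frac i2\oint_{\partial\Omega}s^*\nabla s .$$

Choose a unitary frame $U(\theta)$ that is parallel along the boundary and diagonalizes the monodromy:
$$U(2\pi)=U(0)e^{2\pi i\Lambda},\qquad\Lambda=\operatorname{diag}(\vartheta_j),\quad0\le\vartheta_j<1 .$$
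The trace of the connection form is $\frac n2(z\,d\bar z-\bar z\,dz)$, whose boundary integral is $-2in|\Omega|$. So $R(\theta)=U(\theta)e^{-i\theta\Lambda}$ is smooth and periodic, and $\det R$ has winding number
$$\nu=n|\Omega|/\pi-\operatorname{tr}\Lambda\le n|\Omega|/\pi .$$
If the $j$-th component of $R^{-1}s|_{\partial\Omega}$ is $\sum_kg_{jk}e^{ik\theta}$, then
$$\mathcal Q(s)=\pi\sum_{j,k}(\vartheta_j-k)|g_{jk}|^2.\tag{11}$$

**An index count.** Let $P_-$ be the projection onto the frequencies $k\le0$, acting on the Sobolev space $H^3(S^1;\mathbb C^n)$, and let $\mathcal H_-$ be its range. We use the Gohberg–Krein index theorem (see [BS]): for smooth $\sigma:S^1\to GL_n(\mathbb C)$, the operator $f\mapsto P_-(\sigma f)$ on $\mathcal H_-$ is Fredholm, with index equal to the winding number of $\det\sigma$. The sign is opposite to the usual one because we use $k\le0$.

Put $\Phi=\exp(|z|^2/2-zT^*)$. Then $\det\Phi>0$ and $b^*(\Phi f)=-\Phi\,\partial_zf$. Each $f\in\mathcal H_-$ extends to an antiholomorphic function in $C^2(\overline\Omega)$. For this extension $b^*(\Phi f)=0$, and so $\mathcal Q(\Phi f)\ge0$.

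By (11), the operator $\mathcal Tf=P_-(R^{-1}\Phi f)$ is therefore injective on $\mathcal H_-$. Its index is $-\nu$, so its range has codimension $\nu$.

For $u\in V$, the Cauchy transform gives a smooth solution $s_u$ of $b^*s_u=(u,0,\dots,0)$ that depends linearly on $u$. Suppose $\dim V>\nu$. Then there are $u\ne0$ and $f\in\mathcal H_-$ such that $s=s_u+\Phi f$ satisfies $P_-(R^{-1}s)=0$. By (11), $\mathcal Q(s)\le0$.

However, the first component of $b^*s=(u,0,\dots,0)$ reads $a^*s_1=u$. Hence, with norms in $L^2(\Omega)$,
$$\|u\|^2=\langle au,s_1\rangle\le\|au\|\,\|s_1\|<\sqrt n\,\|u\|\,\|s_1\| .$$
Thus $\mathcal Q(s)\ge n\|s_1\|^2-\|u\|^2>0$, a contradiction. So $\dim V\le\nu$, which proves (10).

### A counterexample

Let $\Omega=\{\varepsilon<|z|^2<3+\varepsilon/2\}$, so that $|\Omega|/\pi=3-\varepsilon/2$. For $u=z^ke^{-|z|^2/2}f(|z|^2)$ with $f$ real,
$$\|au\|^2-\|u\|^2=\pi\int(xf'^2-f^2)\,x^ke^{-x}dx .$$
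For $f=(r-x)_+$, the integral is
$$F_k(r)=\int_0^r\big(x-(r-x)^2\big)x^ke^{-x}dx .$$
Direct integration gives
$$F_0(3)=-4-2e^{-3},\qquad F_1(3)=-1-5e^{-3},\qquad F_2(3)=0,\qquad F_2'(3)=-27e^{-3}.$$

Take $r=3+\varepsilon/2$, and cut $f$ off so that it vanishes for $x\le\varepsilon$. For $k=1,2$, a linear cutoff on $[\varepsilon,2\varepsilon]$ changes the integral by $O(\varepsilon^k)$. For $k=0$, a logarithmic cutoff on $[\varepsilon,\sqrt\varepsilon]$ changes it by $o(1)$.

For small $\varepsilon$, all three integrals are thus negative; the one for $k=2$ equals $-\frac{27}2e^{-3}\varepsilon+O(\varepsilon^2)$. The three functions lie in $H_0^1(\Omega)$. They have different angular momenta, so they are orthogonal both in $L^2$ and for the form. Therefore
$$N_B(3B)\ge3>\frac{B|\Omega|}{2\pi}.\qquad∎$$
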